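\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\ts}{\medskip\noindent{\bf Proof.}\ }
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\RR}{{\bf R}}
\newcommand{\CC}{{\bf C}}
\newcommand{\Qb}{{\overline{\bf Q}}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title{De Rham--Betti classes on products of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every de Rham--Betti class on a product of two K3 surfaces over $\Qb$ is a Hodge class, and that the same is true on any product of K3 surfaces whose Picard numbers are odd and different from $7$ and $17$. We also prove the de Rham--Betti conjecture for all powers of an abelian variety of even dimension $n\geq 4$ whose endomorphism algebra is an imaginary quadratic field acting with multiplicities $(1,n-1)$.
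\end{abstract}

\maketitle

\begin{center}
{\sc Introduction}
\end{center}
\medskip

A de Rham--Betti class on a smooth projective variety over $\Qb$ is a rational cohomology class which, after the usual normalization by a power of $2\pi i$, is also an algebraic de Rham class. The de Rham--Betti conjecture, a consequence of Grothendieck's period conjecture, says that such classes are classes of algebraic cycles (\cite{An3}, 7.5; \cite{BC}). The Hodge filtration plays no role in the definition, and the arithmetic part of the conjecture is the assertion that these classes are Hodge classes.

Bost and Charles \cite{BC} proved the conjecture in codimension one for hyperk\"ahler varieties, by combining a transcendence theorem with the Kuga--Satake construction. Kreutz, Shen and Vial \cite{KSV} proved it for products of elliptic curves. They also showed that de Rham--Betti {\em isometries} between second cohomology groups of hyperk\"ahler varieties respect the Hodge structures, and that de Rham--Betti classes of codimension two on the known hyperk\"ahler varieties are Hodge classes. Ji \cite{Ji} treated abelian fourfolds of type IV and simple CM abelian varieties of prime dimension. To our knowledge, classes of arbitrary codimension on powers of a K3 surface were accessible only when the transcendental lattice has very small rank.

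We show that {\em every} de Rham--Betti morphism between the second cohomology groups of two K3 surfaces, or of two hyperk\"ahler varieties, is a morphism of Hodge structures. We then determine the de Rham--Betti classes in all codimensions on all powers of a K3 surface whose transcendental Hodge structure has a totally real endomorphism field, unless its dimension over that field is five. This includes every K3 surface of Picard number one. Fields of CM-type are covered only in part. Remark \ref{left} lists the cases which remain open.

In the first section we attach groups to the period matrix of an abelian variety and state W\"ustholz's theorem in terms of them. This framework is due to Andr\'e and to \cite{KSV}. In the second section we recall the summands of a Kuga--Satake variety and prove two lemmas on groups which act irreducibly on all of them. The main results, Theorems \ref{one}, \ref{mor} and \ref{prod}, are in the third section. In the last section we apply them to varieties. There a half twist also gives the conjecture, including algebraicity, for a class of simple abelian varieties of unbounded dimension. The algebraicity of the Kuga--Satake correspondence is never used.

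\section{Periods and their groups}

\subsection{De Rham--Betti classes.}
We fix $\Qb\subset\CC$ and put $\QQ(p)=(2\pi i)^p\QQ$. Let $Y$ be a smooth projective variety over $\Qb$. The comparison isomorphism makes $H^k_{dR}(Y/\Qb)$ a $\Qb$-subspace of $H^k(Y,\CC)$. A {\em $\Qb$-de Rham--Betti class} is an element of
$$
\bigl(H^{2p}(Y,\QQ(p))\otimes\Qb\bigr)\,\cap\,H^{2p}_{dR}(Y/\Qb).
$$
It is a {\em de Rham--Betti class} if it lies in $H^{2p}(Y,\QQ(p))$. A de Rham--Betti morphism is a $\QQ$-linear map of cohomology groups whose complexification respects the de Rham subspaces.

\subsection{The groups $P\subset G\subset M$.}\label{groups}
Assume that all Hodge classes on the powers of $Y$ are de Rham--Betti classes. By Deligne \cite{D3} this holds for abelian varieties. Let $M=M(Y)$ be the Mumford--Tate group of $H^*(Y,\QQ)\oplus\QQ(1)$.

The isomorphisms from de Rham to Betti cohomology which respect all Hodge tensors form an $M$-torsor over $\Qb$. The comparison isomorphism is a complex point of it. Choosing a $\Qb$-point of the torsor, we obtain $g\in M(\CC)$ such that the de Rham structure of any representation $V$ of $M$ is
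$$
V_{dR}=g\,V_{\Qb}\subset V_\CC .
$$
The element $g$ is unique up to right multiplication by $M(\Qb)$.

Among the cosets $La$, with $L$ a closed $\Qb$-subgroup and $a\in M(\Qb)$, there is a smallest one containing $g$. We call it $Pa$ and replace $g$ by $ga^{-1}$. The group $P=P(Y)$ is connected, since the components of a coset are cosets. Let $G=G(Y)$ be the smallest $\QQ$-subgroup of $M$ containing $P$. It is connected too. The Lie algebras are denoted by $\fp\subset\fg\subset\fm$.

A vector $v\in V_\Qb$ lies in $V_{dR}$ if and only if $P$ fixes it. Indeed, if $v=gw$ with $w\in V_\Qb$, then $\{m:mw=v\}$ is a coset containing $g$. So it contains $P$, which gives $w=v$ and $Pv=v$. The converse is clear since $g\in P(\CC)$. Consequently:
\begin{itemize}
\item the $\Qb$-de Rham--Betti classes are the invariants of $P$;
\item the de Rham--Betti classes are the rational invariants of $G$.
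\end{itemize}
Thus $G=M$ implies that all de Rham--Betti classes on powers of $Y$ are Hodge classes. The stronger equality $P=M_\Qb$ implies that all $\Qb$-de Rham--Betti classes are $\Qb$-linear combinations of Hodge classes.

Images and inverse images of cosets are cosets, so $P(Y\times Y')\to P(Y)$ and $G(Y\times Y')\to G(Y)$ are surjective. Since $2\pi i$ is transcendental, $P$ acts non-trivially on $\QQ(1)$.

\subsection{W\"ustholz's theorem.}\label{wus}
Let $A$ be an abelian variety over $\Qb$ and let $R$ be the commutant of $\End(A)$ in $\End(H^1(A,\Qb))$. W\"ustholz's theorem (\cite{Wu}, \cite{HW}) says that the periods of $H^1_{dR}(A/\Qb)$ span a $\Qb$-vector space of dimension $\dim R$. Equivalently, $g$ is not in the complexification of a proper subspace of $R$. As $R$ is the linear span of $M$ and $g\in P(\CC)$, we get:

\medskip
\noindent{\bf (W)}\ {\it The groups $P$, $G$ and $M$ have the same linear span in $\End(H^1(A,\Qb))$. Hence they have the same submodules in $H^1(A,\Qb)$, and the same homomorphisms between these submodules.}
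\medskip

In particular $P$ and $G$ are reductive. To compare submodules coming from two abelian varieties we apply (W) to their product. The following standard fact will provide an auxiliary abelian variety over $\Qb$.

\subsection{Lemma.}\label{descent}
{\it Let $B$ be an abelian variety over $\Qb$ and let $A$ be a complex abelian variety. If the kernel of $M(A\times B)\to M(B)$ is central, then $A$ has a model over $\Qb$.}

\ts
Consider the Shimura variety of $M(A\times B)$, with a sufficiently fine level structure. It maps to Siegel moduli spaces containing $A$ and $B$, and both maps are defined over $\Qb$ by the theory of canonical models \cite{D1}. The hypothesis implies that the second map has finite fibres. So the point given by $A\times B$ is defined over $\Qb$, and so is its image $A$.
\qed

\section{The summands of a Kuga--Satake variety}

\subsection{Hodge structures of K3 type.}
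In this paper a Hodge structure of K3 type is an irreducible rational Hodge structure $T$ of type $\{(1,-1),(0,0),(-1,1)\}$, with $\dim T^{1,-1}=1$ and with a polarization $q$. We write
$$
E=\End_{Hod}(T),\qquad n=\dim_ET,\qquad T_\Qb=\bigoplus_{\sigma:E\to\Qb}T_\sigma .
$$
By Zarhin \cite{Za} there are two cases.
\begin{itemize}
\item The field $E$ is totally real. Then the $T_\sigma$ are mutually orthogonal and $M(T)_\Qb=\prod_\sigma SO(T_\sigma)$. Moreover $n\geq3$, see \cite{vG2}.
\item The field $E$ is a CM-field. Then $q$ pairs $T_\sigma$ with $T_{\bar\sigma}$, and for any CM-type $\Sigma$ one has $M(T)_\Qb=\prod_{\sigma\in\Sigma}GL(T_\sigma)$.
\end{itemize}
Here $M(T)$ is the Mumford--Tate group of $T$.

\subsection{The Kuga--Satake variety.}\label{ks}
The Kuga--Satake variety $A_T$ has as its first cohomology group the even Clifford algebra $C^+(T)$. Its Mumford--Tate group is the inverse image of $M(T)$ in $GSpin(T)$, acting by left multiplication \cite{D2}. Thus
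$$
\fm=\QQ\oplus\operatorname{Lie}M(T)\ \subset\ \QQ\oplus\so(T)\ \subset\ C^+(T),
$$
and the scalar component is determined by the action on $\QQ(1)$.

We say that $T$ is {\em defined over $\Qb$} if $A_T$ has a model over $\Qb$. Being a representation of $M(A_T)$, the space $T$ then has a de Rham structure.

\subsection{The summands.}\label{summands}
We describe the irreducible $\fm$-submodules of $C^+(T)_\Qb$ by restricting the spin module of $\so(T)$.

Let $E$ be totally real and let $S_\sigma$ be the spin module of $T_\sigma$. It is irreducible for $n$ odd, and it is the sum of two half-spin modules for $n$ even. The irreducible submodules are the products
\begin{equation}\label{real}
\bigotimes_\sigma U_\sigma,\qquad U_\sigma\ \mbox{an irreducible summand of }S_\sigma .
\end{equation}

Let $E$ be a CM-field. The subspace $\oplus_{\sigma\in\Sigma}T_\sigma$ is maximal isotropic, and the spin module is its exterior algebra twisted by a character $s$ of $M(A_T)$. The irreducible submodules are
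\begin{equation}\label{cm}
s\otimes\bigotimes_{\sigma\in\Sigma}\wedge^{k_\sigma}T_\sigma,\qquad 0\leq k_\sigma\leq n.
\end{equation}
For an imaginary quadratic field these are van Geemen's half twists of the exterior powers of $T$ (\cite{vG1}, 3.8 and 3.10).

In both cases all the modules listed occur, and they are pairwise non-isomorphic. So (W) will apply to all of them at once.

\subsection{}\label{tensor}
We will use the following remark. Suppose that a tensor product of representations of a reductive Lie algebra is irreducible. Then each factor is irreducible, and no simple ideal acts non-trivially on two of the factors. In fact, such an ideal, with orthonormal basis $x_j$, would give the non-scalar equivariant endomorphism $\sum x_j\otimes x_j$.

The next lemma can also be extracted from Dynkin's tables of irreducible subgroups. We use instead a construction which goes back to Cartan and Kostant \cite{Ko}.

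\subsection{Lemma.}\label{orth}
{\it Let $V$ be a non-degenerate quadratic space of dimension $n\geq3$ over $\Qb$, and let $L\subset SO(V)$ be a connected reductive subgroup with
$$
(\wedge^iV)^L=0\qquad(0<i<n).
$$
Then $L=SO(V)$, or $n=5$ and $L\cong PGL_2$ acts irreducibly on $V$.}

\ts
We extend scalars to $\CC$. A maximal compact subgroup of $L$ preserves a Euclidean real form $V_0$ of $V$. Let $\fk\subset\so(V_0)$ be its Lie algebra. It is irreducible on $V_0$, because the volume form of an invariant subspace is invariant.

For $n=3$ a proper subalgebra of $\so(3)$ fixes a vector. For $n=4$ the absence of invariants in $\wedge^2V$ implies that $\fk$ maps onto both simple factors of $\so(4)$. If it were a proper subalgebra, it would be a diagonal $\so(3)$ and would fix a vector.

Let $n\geq5$. Choose an invariant inner product on $\fk$ and an orthonormal basis $a_j$, and put $\omega_j(x,y)=\langle a_jx,y\rangle$. The $4$-form $\sum\omega_j\wedge\omega_j$ is invariant, hence zero. We extend the bracket of $\fk$ and its action on $V_0$ to $\fk\oplus V_0$ by
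$$
[x,y]=\sum_j\omega_j(x,y)\,a_j\qquad(x,y\in V_0).
$$
For $x,y,z,w\in V_0$ we have
$$
\langle[[x,y],z]+[[y,z],x]+[[z,x],y],\,w\rangle=\tfrac12\sum_j(\omega_j\wedge\omega_j)(x,y,z,w)=0 .
$$
The other cases of the Jacobi identity follow from $\fk$-equivariance. So $\fk\oplus V_0$ is a Lie algebra. It has an invariant inner product and trivial centre, and $(\fk\oplus V_0,\fk)$ is an irreducible symmetric pair of compact type.

Let $N$ be the associated simply connected symmetric space. It has dimension $n$ and isotropy algebra $\fk$, and
$$
H^*(N,\RR)=(\wedge^*V_0)^{\fk}.
$$
So $N$ has the real cohomology of a sphere. By Wolf \cite{Wo}, the only simply connected compact symmetric spaces with this property are the spheres and $SU(3)/SO(3)$. These give the two cases of the lemma.
\qed

\subsection{Lemma.}\label{ext}
{\it Let $V$ be a $\Qb$-vector space of even dimension $n$, and let $L\subset GL(V)$ be a connected reductive subgroup which is irreducible on every $\wedge^kV$. Then $L\supset SL(V)$.}

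\ts
Fix a Borel subgroup of $L$, with nilpotent radical $\fn$ and simple root vectors $e_\alpha$. A subspace of dimension $k$ which is stable under the Borel subgroup gives a highest weight line in $\wedge^kV$, so it is unique. Thus the stable subspaces form a single flag $V_0\subset\ldots\subset V_n$. The quotient $V_k/\fn V_k$ is a direct sum of characters, hence it is a line, and $\fn V_k=V_{k-1}$.

For $k\geq2$ let $v\in V_k\setminus V_{k-1}$ be a weight vector. The images of the $e_\alpha v$ span the line $V_{k-1}/V_{k-2}$ and have distinct weights, so exactly one of them is non-zero. Therefore $\sum e_\alpha$ has a single Jordan block on $V$.

A semisimple subalgebra of $\fsl_n$ containing such an element is $\fsl_n$, or $\mathfrak{sp}_n$, or $\so_n$ with $n$ odd, or $\fsl_2$ acting by $\operatorname{Sym}^{n-1}$, or $\fg_2$ with $n=7$ (\cite{Ka}, 11.6). For $n$ even, the proper subalgebras in this list preserve an alternating form and occur only if $n\geq4$. They are then reducible on $\wedge^2V$.
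\qed

\section{Period groups of Hodge structures of K3 type}

\subsection{}
In this section all Hodge structures of K3 type are defined over $\Qb$. Until \ref{left} the groups $P$, $G$, $M$ are those of $A_T$. By (W), the modules (\ref{real}) and (\ref{cm}) remain irreducible and pairwise non-isomorphic under $P$, and thus under $\fp$.

\subsection{Proposition.}\label{main}
{\it
\begin{enumerate}
\item[i)] If $E$ is totally real, the image of $P$ in $M(T)_\Qb$ is a product $\prod_\sigma P_\sigma$. For each $\sigma$, either $P_\sigma=SO(T_\sigma)$, or $n=5$ and $P_\sigma\cong PGL_2$ is irreducible on $T_\sigma$.
\item[ii)] If $E$ is a CM-field, $P$ is irreducible on each $\wedge^kT_\sigma$, and no simple ideal of $\fp$ acts non-trivially on two of the $T_\sigma$ with $\sigma\in\Sigma$. If $I$ is a non-empty set of embeddings containing no conjugate pair, the character $\prod_{\sigma\in I}\det T_\sigma$ is non-trivial on $P$.
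\item[iii)] In both cases the $T_\sigma$ are irreducible and pairwise non-isomorphic $P$-modules. Hence $T$ is an irreducible representation of $G$ over $\QQ$, and $\End_G(T)=E$.
\end{enumerate}}

\ts
i) By \ref{tensor} each $U_\sigma$ is an irreducible $\fp$-module. For $n$ even the two half-spin modules of $T_\sigma$ are not isomorphic under $\fp$, since otherwise two of the modules (\ref{real}) would be. So $\End_\fp(S_\sigma)$ has dimension $1$ for $n$ odd and $2$ for $n$ even. As representations of $\so(T_\sigma)$ we have
$$
\End(S_\sigma)\cong\bigoplus_{i\ {\rm even}}\wedge^iT_\sigma\quad(n\ {\rm odd}),\qquad
\End(S_\sigma)\cong\bigoplus_{i}\wedge^iT_\sigma\quad(n\ {\rm even}).
$$
Since $\wedge^iT_\sigma\cong\wedge^{n-i}T_\sigma$, there are no invariants in $\wedge^iT_\sigma$ for $0<i<n$. Lemma \ref{orth} now determines the image $P_\sigma$ of $P$ in $SO(T_\sigma)$.

The groups $P_\sigma$ are semisimple. A simple ideal of $\fp$ which acts non-trivially on $T_\sigma$ does so on some $U_\sigma$. By \ref{tensor} this happens for at most one $\sigma$. So the image of $P$ is the product of the $P_\sigma$.

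ii) The first two assertions follow from \ref{tensor} and (\ref{cm}). For the last one choose a CM-type $\Sigma\supset I$. The characters $s$ and $s\prod_{\sigma\in I}\det T_\sigma$ both occur in (\ref{cm}), so they are distinct on $P$.

iii) For $E$ totally real the first assertion is clear from i). Let $E$ be a CM-field and suppose that $T_\sigma\cong T_\rho$ under $P$, with $\sigma\neq\rho$. Then $\det T_\sigma\cdot\det T_{\bar\rho}$ is trivial on $P$. If $\bar\rho\neq\sigma$, this contradicts ii) with $I=\{\sigma,\bar\rho\}$. If $\bar\rho=\sigma$, then $\det T_\sigma$ is trivial because $P$ is connected, and this contradicts ii) as well.

It follows that a $G$-submodule of $T_\Qb$ is a sum of some of the $T_\sigma$. The Galois group permutes these transitively, so $T$ is irreducible over $\QQ$. Finally $\End_G(T)$ contains $E$ and has dimension $[E:\QQ]$.
\qed

\subsection{Theorem.}\label{one}
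{\it Let $T$ be a Hodge structure of K3 type defined over $\Qb$.
\begin{enumerate}
\item[a)] If $E$ is totally real and $n\neq5$, then $P(A_T)=M(A_T)_\Qb$.
\item[b)] If $E$ is a CM-field which is abelian over $\QQ$, and $n$ is even or equal to $1$, then $G(A_T)=M(A_T)$. If moreover $E$ is imaginary quadratic, then $P(A_T)=M(A_T)_\Qb$.
\end{enumerate}}

\ts
a) By Proposition \ref{main}, $P$ maps onto the semisimple group $M(T)_\Qb$. So it contains the derived group of $M$, which has codimension one. It also acts non-trivially on $\QQ(1)$, hence it is all of $M$.

b) By Proposition \ref{main} and Lemma \ref{ext}, $P$ contains the derived group of $M$, whose Lie algebra is $\oplus_{\sigma\in\Sigma}\fsl(T_\sigma)$. It remains to consider characters, which we write additively. The space $X^*(M)\otimes\QQ$ has as a basis the Tate character $t$ and the characters $d_\sigma=\det T_\sigma$ for $\sigma\in\Sigma$. One has $d_{\bar\sigma}=-d_\sigma$.

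Let $\Lambda$ be the subspace spanned by the characters which are trivial on $G$. It is stable under the Galois group, as $G$ is defined over $\QQ$. We must show that $\Lambda=0$. If $\lambda\in\Lambda$, then $\lambda+\bar\lambda$ is a multiple of $t$ which lies in $\Lambda$, so it is zero. Therefore the elements of $\Lambda$ can be written uniquely as $\sum_\sigma e(\sigma)d_\sigma$ with $e(\bar\sigma)=-e(\sigma)$. This identifies $\Lambda$ with an ideal of the group algebra of the abelian group $\Gamma=\operatorname{Gal}(E/\QQ)$.

Suppose that $\Lambda\neq0$. Then it contains a minimal ideal. Such an ideal is given by a cyclic quotient $\Gamma\to\ZZ/m$: it consists of the pull-backs of those elements of $\QQ[\ZZ/m]$ which are killed by all non-faithful characters. The product
$$
\prod_{p\mid m,\ p\ {\rm prime}}\bigl([0]-[m/p]\bigr)
$$
is such an element. Its coefficients are $0$ and $\pm1$, because the sums of distinct $m/p$ are distinct modulo $m$.

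So $\Lambda$ contains a non-zero $e$ with values $0,\pm1$. The set $I=\{\sigma:e(\sigma)=1\}$ is non-empty and contains no conjugate pair, and $\sum_{\sigma\in I}d_\sigma\in\Lambda$. Since $G$ is connected, this character is trivial on $G$. This contradicts Proposition \ref{main}.ii.

Let $E$ be imaginary quadratic. The modules (\ref{cm}) with $k=0$ and $k=n$ give an elliptic curve $C$ with complex multiplication which is an isogeny factor of $A_T$. By Chudnovsky \cite{Ch}, the periods of $C$ generate a field of transcendence degree two. Hence $P(C)$ is the two-dimensional torus $M(C)$. The derived group of $M$ has codimension two, so $P=M_\Qb$.
\qed

\subsection{Remark.}\label{left}
We do not determine $G$ in the following cases.
\begin{itemize}
\item $E$ is totally real and $n=5$. We cannot exclude $P_\sigma\cong PGL_2$.
\item $E$ is a CM-field and $n\geq3$ is odd. The group $SO_n$ is irreducible on all exterior powers, so (W) does not exclude it.
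\item $E$ is a CM-field which is not abelian over $\QQ$. Our argument for the characters needs $\Gamma$ to be abelian.
\end{itemize}
The next theorem has no exceptions.

\subsection{Theorem.}\label{mor}
{\it Let $T$ and $T'$ be Hodge structures of K3 type defined over $\Qb$. Then every de Rham--Betti morphism $f:T\to T'$ is a morphism of Hodge structures.}

\ts
Let $G$ and $M$ be the groups of $A_T\times A_{T'}$, so that $f$ is $G$-equivariant. We may assume that $f\neq0$. By Proposition \ref{main}.iii, $f$ is an isomorphism and it carries $\End_G(T)=E$ onto $\End_G(T')=E'$. We identify $E$ and $E'$ in this way. Then $f$ is a sum of isomorphisms $f_\sigma:T_\sigma\to T'_\sigma$.

The forms $q$ and $f^*q'$ are $G$-invariant, and both pair $T_\sigma$ only with $T_{\bar\sigma}$. (In the totally real case $\bar\sigma=\sigma$.) These modules are irreducible, so the two pairings on $T_\sigma\times T_{\bar\sigma}$ are proportional. After multiplying the $f_\sigma$ by suitable non-zero algebraic numbers we therefore obtain a $G$-equivariant isometry $\tilde f:T_\Qb\to T'_\Qb$. It induces an isomorphism of algebras
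$$
F:C^+(T)_\Qb\longrightarrow C^+(T')_\Qb .
$$

By \ref{ks}, an element of $\fm_\Qb$ acts on these two algebras by left multiplication with $c+x$ and $c+x'$. Here $x\in\so(T_\Qb)$ and $x'\in\so(T'_\Qb)$ are its actions on $T$ and $T'$, and the scalar $c$ is the same for both. So $F$ commutes with this element if and only if $F(x)=x'$, that is, if and only if $\tilde f$ commutes with it.

It follows that $F$ is $\fg$-equivariant. By (W) it is $\fm$-equivariant. Hence $\tilde f$, and with it each $f_\sigma$, is $\fm$-equivariant. So $f$ is a morphism of Hodge structures.
\qed

\subsection{Theorem.}\label{prod}
{\it Let $T_1,\ldots,T_r$ be Hodge structures of K3 type defined over $\Qb$. Assume that their endomorphism fields $E_i$ are totally real and that $n_i=\dim_{E_i}T_i$ is different from $4$ and $5$. Then $G(A)=M(A)$ for $A=A_{T_1}\times\cdots\times A_{T_r}$.}

\ts
The Lie algebras $\mathfrak{s}_i=\operatorname{Lie}M(T_i)$ are simple over $\QQ$. The centre of $\fm$ consists of the scalars, and $\fg$ acts non-trivially on $\QQ(1)$. So it suffices to show that the derived algebras of $\fg$ and $\fm$ are equal.

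Both are subalgebras of $\oplus\,\mathfrak{s}_i$ which map onto each summand; for $\fg$ this is Theorem \ref{one}. For such a subalgebra, call $i$ and $j$ {\em linked} if its image in $\mathfrak{s}_i\oplus\mathfrak{s}_j$ is the graph of an isomorphism. By Goursat's lemma the subalgebra is a direct sum of one simple ideal for each class of linked indices. We must therefore show that indices which are linked for $\fg$ are linked for $\fm$.

An isomorphism $\mathfrak{s}_i\cong\mathfrak{s}_j$ matches the simple factors $\so(T_{i,\sigma})$ and $\so(T_{j,\sigma'})$ over $\Qb$, and thus $n_i=n_j$. Under each of these matchings some irreducible summand of $S_{i,\sigma}$ corresponds to a summand of $S_{j,\sigma'}$. This is clear for $n_i\neq8$. For $n_i=8$ it holds because on each side two of the three representations of dimension eight are half-spin representations.

Taking tensor products, we find modules (\ref{real}) for $T_i$ and for $T_j$ which are isomorphic under $\fg$. By (W) they are isomorphic under $\fm$. A simple ideal of $\fm$ which acts non-trivially on them acts non-trivially on both $T_i$ and $T_j$. So $i$ and $j$ are linked for $\fm$.
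\qed

\section{K3 surfaces, hyperk\"ahler varieties and half twists}

\subsection{}\label{geom}
Let $X$ be a K3 surface or, more generally, a projective hyperk\"ahler variety with $b_2\geq4$, defined over $\Qb$. Then
$$
H^2(X,\QQ(1))=NS(X)_\QQ\oplus T(X),
$$
with $T(X)$ of K3 type, and this decomposition respects the de Rham structure. By Deligne \cite{D2} and Andr\'e \cite{An1}, \cite{An2}, the Kuga--Satake variety has a model over $\Qb$ and the Kuga--Satake correspondence is a motivated class. So $T(X)$ is defined over $\Qb$, and its de Rham structure from \ref{ks} is the geometric one. The same holds for the transcendental part of $H^4(X,\QQ(2))$ when $X$ is a smooth cubic fourfold.

\subsection{Theorem.}\label{k3}
{\it
\begin{enumerate}
\item[i)] On a product of two K3 surfaces over $\Qb$, every de Rham--Betti class is a Hodge class.
\item[ii)] The same holds on any product of K3 surfaces over $\Qb$ whose Picard numbers are odd and different from $7$ and $17$.
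\item[iii)] Let $X$ be a K3 surface over $\Qb$ with Picard number $\rho$. Then every de Rham--Betti class on $X^m$ is algebraic in each of the following cases:
\begin{itemize}
\item $m=2$, and $E$ is $\QQ$ or a CM-field;
\item $E=\QQ$, $\rho\neq17$ and $m<22-\rho$;
\item $E$ is an abelian CM-field, $n$ is even or $1$, and $m$ is arbitrary.
\end{itemize}
\end{enumerate}}

\ts
Up to Tate twists, the cohomology of a K3 surface $X$ is the sum of $T(X)$ and a space spanned by algebraic classes.

i) By Proposition \ref{main}.iii there are no non-zero de Rham--Betti classes in $T(X)$. The cup product identifies $T(X)\otimes T(X')$ with $\Hom(T(X),T(X'))$, and Theorem \ref{mor} applies.

ii) If $\rho$ is odd, then $22-\rho=n[E:\QQ]$ is odd. So $E$ is totally real and $n$ is odd. If $n=5$, then $22-\rho$ is $5$ or $15$. Hence Theorem \ref{prod} applies.

iii) The classes are Hodge classes by i) and Theorem \ref{one}. If $E=\QQ$, the invariants of $SO(T)$ in $T^{\otimes j}$ with $j<\dim T$ are generated by $q$, which is algebraic. (Note that $\dim T\geq 3$, so this covers $m=2$.) If $E$ is a CM-field, the Hodge conjecture holds for all powers of $X$, by \cite{Bu} and \cite{RM}.
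\qed

\subsection{Theorem.}\label{hk}
{\it Let $X$ and $X'$ be projective hyperk\"ahler varieties over $\Qb$ with $b_2\geq4$.
\begin{enumerate}
\item[i)] Every de Rham--Betti morphism $H^2(X,\QQ)\to H^2(X',\QQ)$ is a morphism of Hodge structures.
\item[ii)] Assume that $X$ is of $K3^{[k]}$, generalized Kummer, $OG6$ or $OG10$ type, that $E$ is totally real and that $n\neq5$. Then every $\Qb$-de Rham--Betti class on a power of $X$ is a $\Qb$-linear combination of Hodge classes. The same holds for smooth cubic fourfolds with $E$ totally real and $n\neq5$.
\end{enumerate}}

\ts
The first assertion follows from Proposition \ref{main}.iii and Theorem \ref{mor}.

For the second, put $Y=X\times A_{T(X)}$. The Andr\'e motive of $X$ is abelian (\cite{So}, \cite{FFZ}, and \cite{An2} for cubics). So Hodge classes on powers of $Y$ are motivated \cite{An2}, and \ref{groups} applies to $Y$.

The map $M(Y)\to M(A_{T(X)})$ has finite kernel. For cubics this is clear. For hyperk\"ahler varieties it holds because the Hodge structure on $H^*(X,\QQ)$ is induced, through a rational representation of $\so(H^2(X,\QQ))$, by the one on $H^2(X,\QQ)$, see \cite{LL}. By Theorem \ref{one} the group $P(Y)$ maps onto $M(A_{T(X)})_\Qb$. As $M(Y)$ is connected, $P(Y)=M(Y)_\Qb$.
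\qed

\subsection{}
For an abelian variety $B$, applying (W) to $B$ alone says little about the derived group of $P(B)$. If $H^1(B,\QQ)$ is the half twist of a Hodge structure of K3 type, then the other summands (\ref{cm}) supply the missing conditions. The case $n=4$ of the next theorem lies in the range studied in \cite{Ji}.

\subsection{Theorem.}\label{unitary}
{\it Let $B$ be an abelian variety over $\Qb$ of even dimension $n\geq4$. Assume that $K=\End(B)\otimes\QQ$ is an imaginary quadratic field which acts on $H^{1,0}(B)$ with multiplicities $(1,n-1)$. Then $P(B)=M(B)_\Qb$, and every de Rham--Betti class on a power of $B$ is a polynomial in divisor classes.}

\ts
Let $V=H^1(B,\QQ)$. Since the multiplicities are coprime, a theorem of Ribet \cite{Ri} shows that the Hodge group of $B$ is the full unitary group of $V$, and that all Hodge classes on powers of $B$ are polynomials in divisor classes.

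Let $\sigma$ be the embedding of $K$ with $\dim V_\sigma^{1,0}=1$. Let $L$ be the Hodge structure of weight one on $K$ for which $L_\sigma$ has type $(0,1)$, and put
$$
T=\Hom_K(L,V),\qquad\mbox{so that}\quad V=T\otimes_KL .
$$
In the terminology of \cite{vG1}, $V$ is the half twist of $T(-1)$. The space $T_\sigma$ is the sum of a line of type $(1,-1)$ and a hyperplane of type $(0,0)$. The derived group of $M(T)$ is $SL(T_\sigma)$ over $\Qb$, and $T_\sigma$ is not self-dual for this group. So $T$ is of K3 type with $E=K$.

We take $\Sigma=\{\sigma\}$ in (\ref{cm}). Since $s\otimes T_\sigma$ has only the types $(1,0)$ and $(0,1)$, the character $s$ has type $(0,1)$. Thus $s=L_\sigma$ and $s\otimes T_\sigma=V_\sigma$. Hence $B$ is an isogeny factor of $A_T$, as in \cite{vG1}, 3.10.

The kernel of $M(A_T\times B)=M(A_T)\to M(B)$ is central, because $\fsl(T_\sigma)$ acts faithfully on $V_\sigma$. By Lemma \ref{descent}, $T$ is defined over $\Qb$. Theorem \ref{one}.b gives $P(A_T)=M(A_T)_\Qb$, and projecting to the factor $B$ completes the proof.
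\qed

\subsection{Example.}
Van Luijk \cite{vL} constructed quartic surfaces over $\QQ$ with geometric Picard number one. Theorem \ref{k3}.ii applies to all products of these surfaces, without any knowledge of their fields $E$.

For an example with complex multiplication, let $f\in\Qb[t]$ have degree $12$ and distinct roots. Let $B$ be the part of the Jacobian of $y^6=f(t)$ on which the covering group acts by primitive characters. It has dimension $10$, and $\QQ(\sqrt{-3})$ acts on it with multiplicities $(1,9)$. Its first cohomology group is the half twist of a $20$-dimensional Hodge structure in the second cohomology group of the K3 surface
$$
X:\quad y^2=x^3+f(t),
$$
see \cite{vG1}, 3.11. Suppose that $\End(B)\otimes\QQ=\QQ(\sqrt{-3})$. Then this Hodge structure is the transcendental part, with $E=\QQ(\sqrt{-3})$ and $n=10$. By Theorems \ref{k3} and \ref{unitary}, all de Rham--Betti classes on all powers of $X$ and on all powers of $B$ are algebraic.

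\end{document}
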